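\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\dm}{\mathfrak{m}}
\newcommand{\fin}{f_{\mathrm{in}}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[The Landau--Coulomb equation in the whole space]{Thermalization of large solutions and the dynamics near vacuum for the Landau--Coulomb equation}
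\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spatially inhomogeneous Landau equation on $\R^3$ with very soft and Coulomb potentials, $\gamma\in[-3,-2]$. We prove that every renormalized solution with finite mass, energy, second spatial moment and entropy thermalizes: its $L^1$ distance to the local Maxwellians tends to zero as $t\to\infty$. No smallness, regularity or lower bound is assumed. The conclusion is false for $\gamma\in(-2,0)$.

For the Coulomb potential we also describe solutions near vacuum, uniformly in time, for smooth profiles $g$ which may have compact support. Along free characteristics, the solution with datum $\eps g$ follows the homogeneous Landau flow \emph{in the position variable}, on the time scale $1/\eps$. For product profiles this holds for every renormalized solution. For general profiles it holds for every smooth solution whose supremum grows no faster than $\exp(t^\alpha)$, $\alpha<2$.
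\end{abstract}
\maketitle

\section{Introduction}
Consider a finite mass of colliding particles released into empty space. In the Landau model its density $f(t,x,v)\geq0$, with $x,v\in\R^3$, solves
\begin{equation}\label{e.landau}
\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad f|_{t=0}=\fin,
\end{equation}
where
\begin{gather*}
Q(h,f)(v):=\nabla_v\cdot\int a(v-v_*)\big(h(v_*)\nabla f(v)-f(v)\nabla h(v_*)\big)\dd v_*,\\
a(z):=|z|^{\gamma+2}\Big(I-\frac{z\otimes z}{|z|^2}\Big).
\end{gather*}
The exponent $\gamma=-3$ is the Coulomb interaction, for which the equation was derived.

Collisions push the gas towards a local Maxwellian, while transport dilutes it and makes collisions rarer. Luk \cite{Lu19} for $\gamma\in(-2,0)$, and Chaturvedi \cite{Ch22} for hard potentials, proved that dilution wins near vacuum: the function
\[
f^\sharp(t,x,v):=f(t,x+tv,v)
\]
converges, and its limit need not be in equilibrium. We show that for $\gamma\leq-2$ collisions always win, whatever the size or shape of the datum. We only ask that
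\begin{equation}\label{e.data}
\iint\fin\big(1+|x|^2+|v|^2+|\log\fin|\big)\dd x\dd v\leq K_0<\infty .
\end{equation}
Such data have global renormalized solutions \cite{Vi96,AV04}; see Definition~\ref{d.sol}.

Let $\M\subset L^1(\R^3)$ consist of $0$ and the Maxwellians $\rho(2\pi\theta)^{-3/2}e^{-|v-u|^2/2\theta}$, with $\rho,\theta>0$ and $u\in\R^3$. The $L^1$ distance from $f(x,v)$ to the local Maxwellians is
\[
\dm(f):=\int\dist_{L^1}\big(f(x,\cdot),\M\big)\dd x .
\]

\begin{theorem}\label{t.large}
Let $\gamma\in[-3,-2]$, let $\fin$ satisfy \eqref{e.data}, and let $f$ be any global renormalized solution of \eqref{e.landau}. Then
\begin{equation}\label{e.main}
\lim_{t\to\infty}\dm(f(t))=0 .
\end{equation}
Moreover, the following hold.
\begin{enumerate}
\item For every $\delta>0$, $\int_1^\infty \mathbf 1_{\{\dm(f(t))>\delta\}}\,t^{-3-\gamma}\dd t\leq C(\delta,K_0,\gamma)$.
\item If $f^\sharp(t_n)\to f_\infty$ in $L^1(\R^6)$ along some sequence $t_n\to\infty$, then $f_\infty(\cdot,v)\in\M$ for almost every $v$.
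\item The functions $t^3\int f(t,t\,\cdot,v)\dd v$ and $\int f(t,x,\cdot)\dd x$ converge weakly in $L^1(\R^3)$ to a common limit, which carries all the mass.
\end{enumerate}
\end{theorem}

Our second result identifies the Maxwellians near vacuum. Let $\gamma=-3$. A \emph{profile} is a Schwartz function $g\geq0$ on $\R^6$ of integral one such that $|\partial_x^\alpha g|\leq C_\alpha e^{-c|x|^2}$ for some $c>0$ and all $\alpha$. No lower bound is imposed, so every $C_c^\infty$ probability density is a profile.

For each $v$, let $\bar g(\tau,\cdot,v)$ solve the homogeneous equation $\partial_\tau h=Q(h,h)$ \emph{in the variable $x$}, with datum $g(\cdot,v)$. As $\tau\to\infty$ it converges to the element $M_g(\cdot,v)$ of $\M$ with the same mass, mean and variance as $g(\cdot,v)$. Put
\begin{gather*}
\rho_g(v):=\int g\dd x,\qquad \theta_*:=\frac13\iint|x|^2g,\qquad M_g^*(x,v):=\rho_g(v)\frac{e^{-|x|^2/2\theta_*}}{(2\pi\theta_*)^{3/2}},\\
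\Delta(g):=\iint M_g\log\frac{M_g}{M^*_g}\geq0 .
\end{gather*}
Thus $\Delta(g)=0$ exactly when the nonzero $g(\cdot,v)$ are centered and have a common variance. After a translation in $x$, this is true of every product $g=g_1(x)g_2(v)$.

\begin{theorem}\label{t.vacuum}
Let $\gamma=-3$ and let $g$ be a profile. Let $g_\eps$ be probability densities such that, as $\eps\to0$,
\[
\iint(1+|x|^2+|v|^2)|g_\eps-g|\to0,\qquad \iint g_\eps\log g_\eps\to\iint g\log g .
\]
Let $f_\eps$ be any renormalized solution on $[0,T_\eps)$, $T_\eps\leq\infty$, with datum $\eps g_\eps$. For $t<T_\eps$ set
\[
\mathcal E_\eps(t):=\norm{\eps^{-1}f_\eps^\sharp(t)-\bar g(\eps t)}_{L^1(\R^6)} .
\]
\begin{enumerate}
\item For every $L<\infty$, $\sup_{t\leq L/\eps}\mathcal E_\eps(t)\to0$ as $\eps\to0$.
\item $\limsup_{\eps\to0}\sup_{t<T_\eps}\mathcal E_\eps(t)\leq\sqrt{8\Delta(g)}$. In particular, $\mathcal E_\eps\to0$ uniformly in time if $\Delta(g)=0$.
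\item Suppose that the $f_\eps$ are smooth solutions, and that $\norm{f_\eps(t)}_{L^\infty}\leq\exp((1+t)^\alpha)$ for a fixed $\alpha<2$. Then $\sup_{t<T_\eps}\mathcal E_\eps(t)\to0$, whatever the value of $\Delta(g)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The threshold $\gamma=-2$ is sharp. For $\gamma\in(-2,0)$, the function $\eps^{-1}f^\sharp_\eps$ stays near $g$ for all time, and \eqref{e.main} fails; see Remark~\ref{r.sharp}. In the Coulomb case Theorem~\ref{t.vacuum} shows that $g$ is replaced by its Gaussian projection $M_g$, however small the amplitude.
\end{remark}

\begin{remark}
We state what is \emph{not} proved here. We do not show that solutions remain smooth; for general small data with $\gamma=-3$ we leave this open. Theorem~\ref{t.large} does not say that the parameters of the approximating Maxwellians converge strongly. Part (3) of Theorem~\ref{t.vacuum} is conditional on the growth bound. The other assertions of the two theorems are unconditional.
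\end{remark}

\subsection{Related works}
\begin{enumerate}
\item \textbf{Dispersion dominated regime.} For the cutoff Boltzmann equation, stability of vacuum goes back to Illner--Shinbrot \cite{IS84}. Bardos--Gamba--Golse--Levermore \cite{BGGL16} built a scattering theory near traveling Maxwellians of small mass. Long range interactions with $\gamma>-2$ were treated in \cite{Lu19,Ch22,Ch21,HL23}. These results are all perturbative.

\item \textbf{Very soft potentials.} He--Li \cite{HL23} rescaled the equation along the free expansion and singled out $\gamma\leq-2$ as a strong collision regime. Chaturvedi--Luk \cite{CL26} proved that the microscopic part decays for the Coulomb equation linearized at a traveling Maxwellian. Theorem~\ref{t.large} is a nonlinear, large data counterpart of that decay.

The closest work is that of Li \cite{Li26}, from which we take the word \emph{leaf} and the comparison with homogeneous flows. For $\gamma\in[-3,-2]$, Li constructs global classical solutions and proves that they relax, with sharp rates. The data there are small, strictly positive, analytic in $v$ with a polynomial tail, and perturbed Gaussians in $x$. For those data the conclusions of \cite{Li26} are much finer than ours. Theorem~\ref{t.large} needs none of these assumptions. Theorem~\ref{t.vacuum} allows compact support and rough perturbations.

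\item \textbf{Large data.} Renormalized solutions with defect measure come from the work of Lions \cite{Lio94}, Villani \cite{Vi96} and Alexandre--Villani \cite{AV04}. Their long time behavior is considered in \cite{Vi96}. The classical compactness method identifies limits of time translates, but in the whole space these limits vanish. In bounded geometries, convergence with rates is known under uniform regularity assumptions \cite{DV05}. For continuation criteria see \cite{GHS26}, and for blow-up with very hard potentials see \cite{BCGJVY26}.

\item \textbf{Homogeneous equation.} We use the global regularity theorem of Guillen--Silvestre \cite{GS25} and the convergence theorem of Carrapatoso--Desvillettes--He \cite{CDH17}. They are needed only for Theorem~\ref{t.vacuum}.
\end{enumerate}

\subsection{Proof strategy}
\begin{enumerate}
\item \textbf{Leaf variables.} As in \cite{HL23,Li26}, we pass to $z=x/t$ and $w=x-tv$, in which
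\[
\partial_tF-t^{-2}w\cdot\nabla_zF=t^{-3-\gamma}Q(F,F).
\]
Here the mass stays tight. The transport coefficient is integrable in time, and the collision coefficient is not. The $H$-theorem then gives \eqref{e.main} at \emph{most} times.

\item \textbf{From most times to all times.} Renormalized solutions are only known to be weakly continuous. In the variable $z$, the mean free path tends to zero. We must therefore rule out brief departures from equilibrium at ever finer scales. We do so by showing that $F(t_*)$ is close in $L^1$ to $F(t)$ for all $t$ slightly before $t_*$.

\item \textbf{A one-sided $L^1$ estimate.} Renormalized solutions satisfy an inequality for concave functions of $F$. We apply it to $\min(F,\bar G)$, where $\bar G$ is smooth, in the manner of Kato and Kruzhkov. Conservation of mass turns the result into an $L^1$ stability estimate. Its error is \emph{linear} in $F$, so regions of high density do no harm.

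\item \textbf{Choosing the time scale.} We need a smooth $\bar G$ close to $F$ shortly before $t_*$. Velocity averaging on a full collision time gives too little. We pigeonhole over many short dyadic windows, and find one on which the defect measure is small. On that window, averaging gives exactly the regularity that the $L^1$ estimate can propagate up to $t_*$.

\item \textbf{Near vacuum.} The $L^1$ estimate handles $t\leq L/\eps$. Afterwards one would like local conservation of energy, but the energy flux is not controlled. If $\Delta(g)=0$, the limit $M_g$ minimizes the entropy under the constraints that \emph{are} available. In general we use the local entropy inequality in place of the local energy balance, an idea familiar from compressible fluids \cite{FN12}. The growth bound serves only to make the entropy flux integrable.
\end{enumerate}

\subsection{Paper organization}
Section~\ref{s.notation} fixes the notation and the notion of solution, and Section~\ref{s.leaf} introduces the leaf variables. The three main tools are proved in Sections~\ref{s.stab}, \ref{s.diss} and~\ref{s.avg}. Theorem~\ref{t.large} is proved in Section~\ref{s.large} and Theorem~\ref{t.vacuum} in Section~\ref{s.vacuum}.

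\section{Notations and solutions}\label{s.notation}
We write $\jap{w}=\sqrt{1+|w|^2}$, $\norm{\cdot}_p=\norm{\cdot}_{L^p(\R^6)}$, and $B_R$ for the ball of radius $R$ about $0$ in $\R^3$. Throughout, $\gamma\in[-3,0)$.

\textbf{Coefficients.} Let $b=\nabla\cdot a=-2|z|^\gamma z$ and $c=-\nabla\cdot b$. Thus $c=2(\gamma+3)|z|^\gamma$ if $\gamma>-3$, and $c=8\pi\delta_0$ if $\gamma=-3$. With $\bar a[h]=a*h$, $\bar b[h]=b*h$ and $\bar c[h]=c*h$,
\[
Q(h,f)=\bar a[h]:\nabla^2f+\bar c[h]f .
\]
The kernels are locally finite measures, and away from the origin they grow at most like $|z|^{\gamma+2}$. Hence
\begin{equation}\label{e.coef}
\int\jap{w}^{-6}\big(|\bar a[h]|+|\bar b[h]|+|\bar c[h]|\big)\dd w\leq C\int\jap{w}^{(\gamma+2)_+}|h|\dd w .
\end{equation}
In particular, for $\gamma\leq-2$,
\begin{equation}\label{e.Qbound}
\norm{Q(h,f)}_{L^1(\R^3)}\leq C\norm{h}_{L^1(\R^3)}\sup_w\jap{w}^6\big(|f|+|\nabla^2f|\big).
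\end{equation}

\textbf{Entropy and its production.} We write $H(h)=\int h\log h$, on $\R^3$ or $\R^6$. For $h\geq0$ on $\R^3$, with $h_*=h(w_*)$, set
\[
D(h):=2\iint|w-w_*|^\gamma\big|\mathsf R\sqrt{hh_*}\big|^2\dd w\dd w_*,\qquad
\mathsf R:=(w-w_*)\times(\nabla_w-\nabla_{w_*}).
\]
Derivatives are taken in the sense of distributions, and $D(h)=\infty$ if $\mathsf R\sqrt{hh_*}\notin L^2_{\rm loc}$. If $h_n\to h$ in $L^1$, then $\sqrt{h_nh_{n*}}\to\sqrt{hh_*}$ in $L^2$. So $D$ is lower semicontinuous on $L^1$.

For $G\geq0$ on $\R^6$ put
\[
\mathcal N(G):=\iint G\big(1+|z|^2+|w|^2+|\log G|\big)\dd z\dd w.
\]
We often use the elementary inequality
\begin{equation}\label{e.neg}
y\log_-y\leq\Psi y+2e^{-\Psi/2}\qquad(y,\Psi\geq0).
\end{equation}

\begin{lemma}\label{l.entropy}
A sequence $G_n$ with $\mathcal N(G_n)$ bounded is weakly precompact in $L^1$. Suppose that such a sequence converges weakly to $G$.
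\begin{enumerate}
\item $\iint\Theta G\log G\leq\liminf\iint\Theta G_n\log G_n$ for every bounded $\Theta\geq0$.
\item If $\limsup H(G_n)\leq H(G)$, then $G_n\to G$ and $G_n\log G_n\to G\log G$ in $L^1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The compactness is the Dunford--Pettis theorem. Part (1) follows from convexity and \eqref{e.neg} with $\Psi=|z|+|w|$. For (2), note that
\[
\iint\frac{(G_n-G)^2}{G_n+G}\leq C\Big[H(G_n)+H(G)-2H\Big(\frac{G_n+G}2\Big)\Big].
\]
The right side tends to zero by (1), so $G_n\to G$ in $L^1$. The negative parts of $G_n\log G_n$ converge by \eqref{e.neg} and Vitali's theorem. The positive parts then converge by Scheff\'e's lemma.
\end{proof}

\textbf{Renormalized solutions.} Call $\beta\in C^2([0,\infty))$ \emph{admissible} if it is concave and nondecreasing, $\beta(0)=0$, and $(1+y)^2\beta'(y)$ is bounded. Then $\beta$ is bounded and $0\leq y\beta'(y)\leq\beta(y)$. With the coefficients evaluated at $f$, set
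\begin{gather*}
\mathcal L\varphi:=\bar a:\nabla_v^2\varphi+2\bar b\cdot\nabla_v\varphi,\qquad
\mathfrak d_\beta:=-\beta''(f)\,\bar a\nabla_vf\cdot\nabla_vf\geq0,\\
\mathcal A_\beta[\varphi]:=\beta(f)\mathcal L\varphi+\bar c\,\big(f\beta'(f)-\beta(f)\big)\varphi .
\end{gather*}
For smooth $f$ one has $\int\beta'(f)Q(f,f)\varphi\dd v=\int(\mathcal A_\beta[\varphi]+\mathfrak d_\beta\varphi)\dd v$.

\begin{definition}\label{d.sol}
A \emph{renormalized solution} on $[0,T)$ is a function $f\geq0$, weakly continuous in time with values in $L^1(\R^6)$, such that $f(0)=\fin$ and the following hold.
\begin{enumerate}
\item For a.e.\ $(t,x)$ and all $N$, $\min(f,N)\in H^1_{\rm loc}(\R^3_v)$. For every admissible $\beta$ and every $0\leq\varphi\in C_c^\infty((0,T)\times\R^6)$,
\begin{equation}\label{e.renorm}
-\iiint\beta(f)(\partial_t+v\cdot\nabla_x)\varphi\geq\iiint\big(\mathcal A_\beta[\varphi]+\mathfrak d_\beta\varphi\big).
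\end{equation}
\item $\partial_t\int f\dd v+\nabla_x\cdot\int vf\dd v=0$ in the sense of distributions.
\item For all $t$,
\begin{gather*}
\iint|v|^2f(t)\leq\iint|v|^2\fin,\qquad\iint|x-tv|^2f(t)\leq\iint|x|^2\fin,\\
H(f(t))+\int_0^t\!\int D(f)\dd x\dd t'\leq H(\fin).
\end{gather*}
\end{enumerate}
A \emph{smooth solution} is a nonnegative classical solution in $C^1([0,T);\mathcal S(\R^6))$.
\end{definition}

The difference of the two sides of \eqref{e.renorm} is the defect measure. Under \eqref{e.data}, global solutions are constructed in \cite{Vi96}; see also \cite{AV04}. Properties (2) and (3) express the basic conservation laws and the $H$-theorem, in the form that survives those constructions. If \eqref{e.renorm} is given only for strictly concave increasing $\beta$, apply it to $\beta+\delta y/(1+y)$ and let $\delta\to0$. Smooth solutions are renormalized solutions.

Call $t_1$ a \emph{regular time} if it is a right Lebesgue point of $t\mapsto f(t)\in L^1$. Almost every time is regular. So is $t_1=0$, by the entropy inequality and Lemma~\ref{l.entropy}(2).

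\section{Leaf variables}\label{s.leaf}
It is convenient to consider the equation
\begin{equation}\label{e.general}
\T G=\kappa(t)Q(G,G),\qquad \T:=\partial_t+p(t)\,w\cdot\nabla_z,
\end{equation}
for $G(t,z,w)$, with smooth $p$ and $\kappa>0$. The operator $Q$ acts in $w$. By a \emph{solution} of \eqref{e.general} we mean a weakly continuous $G\geq0$, with $\mathcal N(G)$ locally bounded in time, which satisfies the analogues of (1) and (2) in Definition~\ref{d.sol}. That is, $\partial_t+v\cdot\nabla_x$ is replaced by $\T$, and the right side of \eqref{e.renorm} carries the factor $\kappa$. This notion is preserved under changes of the time variable.

The continuity equation gives, for bounded Lipschitz $\chi(z)$ and all $t_1<t_2$,
\begin{equation}\label{e.mass}
\Big|\iint\chi\,\big(G(t_2)-G(t_1)\big)\Big|\leq\norm{\nabla\chi}_\infty\int_{t_1}^{t_2}|p|\,\norm{wG}_1\dd t .
\end{equation}
If $t_1$ is regular, $t_2>t_1$ is arbitrary, and $\varphi\geq0$ is smooth with compact support in $(z,w)$, then
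\begin{equation}\label{e.integrated}
\Big[\iint\beta(G)\varphi\Big]_{t_1}^{t_2}\geq\int_{t_1}^{t_2}\!\!\iint\Big(\beta(G)\T\varphi+\kappa\mathcal A_\beta[\varphi]+\kappa\mathfrak d_\beta\varphi\Big).
\end{equation}
To see this, multiply $\varphi$ by cutoffs in time. At $t_1$ we use regularity. At $t_2$ we use that the concave functional $G\mapsto\iint\beta(G)\varphi$ is weakly upper semicontinuous.

For $t\geq1$ define
\begin{equation}\label{e.leaf}
F(t,z,w):=f(t,tz,z-w/t),\qquad\text{so that}\quad z=x/t,\quad w=x-tv .
\end{equation}
The function $F(t,z,\cdot)$ is the \emph{leaf} at $z$. Note that
\begin{equation}\label{e.shear}
f^\sharp(t,w,z)=F(t,z+w/t,w).
\end{equation}
The shear $(z,w)\mapsto(z+w/t,w)$ acts isometrically on $L^1$. It converges strongly to the identity as $t\to\infty$.

\begin{lemma}\label{l.leaf}
Let $f$ be a renormalized solution on $[0,T)$. Then $F$ solves \eqref{e.general} on $[1,T)$ with $p=-t^{-2}$ and $\kappa=t^{-3-\gamma}$. Moreover $\dm(F(t))=\dm(f(t))$, and
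\begin{equation}\label{e.leafbounds}
\iint|w|^2F(t)\leq\iint|x|^2\fin,\qquad H(F(t))+\int_1^t\!\kappa\int D(F)\dd z\dd t'\leq H(\fin).
\end{equation}
There is $K=K(K_0)\geq1$ such that
\begin{equation}\label{e.K}
\sup_{1\leq t<T}\mathcal N(F(t))+\int_1^T\!\kappa\int D(F)\dd z\dd t\leq K .
\end{equation}
If $\eps^{-1}\fin$ satisfies \eqref{e.data}, the same statements hold for $\eps^{-1}f$, $\eps^{-1}F$ and $\eps^{-1}\fin$, with $\kappa=\eps t^{-3-\gamma}$.
\end{lemma}
\begin{proof}
The change of variables preserves Lebesgue measure, and takes $\partial_t+v\cdot\nabla_x$ to $\partial_t-t^{-2}w\cdot\nabla_z$. At fixed $(t,x)$ we have $v-v_*=-(w-w_*)/t$, $\nabla_v=-t\nabla_w$ and $\dd v_*=t^{-3}\dd w_*$. By homogeneity of the kernels, each of $\mathcal A_\beta$, $\mathfrak d_\beta$ and $\int D\dd x$ acquires the factor $t^{-3-\gamma}$. The set $\M$ is invariant under the affine map $v\mapsto w$. This gives the equation, the identity for $\dm$, and \eqref{e.leafbounds}.

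Since $|z|\leq|v|+|w|$, the second moments of $F$ are bounded. Then \eqref{e.K} follows from \eqref{e.leafbounds} and \eqref{e.neg}. For the last claim, use conservation of mass, $H(\eps G)=\eps H(G)+\eps\log\eps\norm{G}_1$, and $D(\eps h)=\eps^2D(h)$.
\end{proof}

\section{An \texorpdfstring{$L^1$}{L1} stability estimate}\label{s.stab}
\begin{proposition}\label{p.stab}
Let $G$ solve \eqref{e.general}, let $t_1$ be regular and let $t_2>t_1$. Let $\bar G$ be smooth on $[t_1,t_2]\times\R^6$, with $0\leq\bar G\leq C\jap{w}^{-6}$. Let $0\leq\chi\in C_c^\infty(\R^3_z)$, or $\chi\equiv1$. Suppose that $\iint\chi\bar G$ is finite and constant in time. Then
\begin{equation}\label{e.stab}
\begin{split}
\norm{\chi(G-\bar G)(t_2)}_1\leq{}&\norm{\chi(G-\bar G)(t_1)}_1+2\int_{t_1}^{t_2}\norm{\chi(\T\bar G-\kappa Q(G,\bar G))}_1\dd t\\
&+3\norm{\nabla\chi}_\infty\int_{t_1}^{t_2}|p|\,\norm{wG}_1\dd t .
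\end{split}
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1: smoothing the minimum.} Let $0\leq\vartheta\in C_c^\infty((0,\delta))$ have integral one. For $q\geq0$ the function
\[
\beta_q(y):=\int\min(y,q+s)\vartheta(s)\dd s
\]
is admissible. For $y,\bar y\geq0$ put
\[
\Phi(y,\bar y):=\int_0^\infty\beta_q(y)\vartheta(q-\bar y)\dd q=y-P(y-\bar y),
\]
where $P(d):=\iint(d-s-s')_+\vartheta(s)\vartheta(s')\dd s\dd s'$ is smooth and convex. Write $\Phi,\Phi_1,\Phi_2,\dots$ for $\Phi$ and its partial derivatives, evaluated at $(G,\bar G)$. Then
\begin{gather*}
|\Phi-\min(G,\bar G)|\leq2\delta,\qquad 0\leq\Phi_2\leq1,\qquad|G\Phi_1+\bar G\Phi_2-\Phi|\leq2\delta,\\
\Phi_{11}=\Phi_{22}=-\Phi_{12}=-P''(G-\bar G).
\end{gather*}

\emph{Step 2: the collision terms.} Let $0\leq\psi\in C_c^\infty(\R^6)$. Apply \eqref{e.integrated} with $\beta=\beta_q$ and $\varphi=\vartheta(q-\bar G)\psi$, and integrate in $q$. This gives
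\[
\Big[\iint\Phi\psi\Big]_{t_1}^{t_2}\geq\int_{t_1}^{t_2}\!\!\iint\big(\Phi\T\psi+\psi\Phi_2\T\bar G\big)+\int_{t_1}^{t_2}\!\!\int\kappa J\dd z\dd t .
\]
Here, with $\nabla=\nabla_w$ and the coefficients evaluated at $G$,
\begin{align*}
J=\int\Big(&\Phi\mathcal L\psi+2\Phi_2\,\bar a\nabla\bar G\cdot\nabla\psi\\
&+\psi\big[\Phi_2\mathcal L\bar G+\Phi_{22}\,\bar a\nabla\bar G\cdot\nabla\bar G-\Phi_{11}\,\bar a\nabla G\cdot\nabla G+\bar c\,(G\Phi_1-\Phi)\big]\Big)\dd w .
\end{align*}
For a.e.\ $(t,z)$ we have $\Phi_2\in H^1_{\rm loc}\cap L^\infty$ and $\bar a\in W^{1,1}_{\rm loc}\cap L^2_{\rm loc}$ in $w$. Hence $\psi\Phi_2\bar a\nabla\bar G\in W^{1,1}$, and its divergence has integral zero. Subtracting twice this divergence, we find
\begin{align*}
J=\int\Big(\Phi\mathcal L\psi+\psi\big[&-\Phi_2Q(G,\bar G)+P''\,\bar a\nabla(G-\bar G)\cdot\nabla(G-\bar G)\\
&+\bar c\,(G\Phi_1+\bar G\Phi_2-\Phi)\big]\Big)\dd w .
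\end{align*}
The term with $P''$ is nonnegative. By \eqref{e.coef}, the last term contributes $O(\delta)$ after integration in $(t,z)$. Letting $\delta\to0$, we obtain, for $\underline G:=\min(G,\bar G)$,
\[
\Big[\iint\underline G\psi\Big]_{t_1}^{t_2}\geq\int_{t_1}^{t_2}\!\!\iint\Big(\underline G\,(\T\psi+\kappa\mathcal L\psi)-\psi\,|\T\bar G-\kappa Q(G,\bar G)|\Big).
\]

\emph{Step 3: removing the cutoffs.} Take $\psi=\chi(z)\chi_0(w/R)$, with $\chi\in C_c^\infty$ and $\chi_0$ a standard cutoff. Since $\underline G\leq C\jap{w}^{-6}$, the term with $\mathcal L\psi$ is $O(1/R)$ by \eqref{e.coef}. Therefore
\[
\Big[\iint\chi\underline G\Big]_{t_1}^{t_2}\geq-\int_{t_1}^{t_2}\Big(\norm{\chi(\T\bar G-\kappa Q(G,\bar G))}_1+\norm{\nabla\chi}_\infty|p|\,\norm{wG}_1\Big)\dd t .
\]
The case $\chi\equiv1$ follows by taking $\chi=\chi_0(z/R)$ and letting $R\to\infty$. Finally, combine this inequality with \eqref{e.mass} and $|G-\bar G|=G+\bar G-2\underline G$.
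\end{proof}

\begin{remark}\label{r.sharp}
Let $\gamma\in(-2,0)$ and $\fin=\eps g$, with $0\leq g\in C_c^\infty$. Fix a regular time $t_1\in(1,2)$. Apply Proposition~\ref{p.stab} with $\chi\equiv1$ to $\eps^{-1}f$ and $g(x-tv,v)$ on $[0,t_1]$. Then apply it to $\eps^{-1}F$ and $g(w,z-w/t)$ for $t\geq t_1$. By \eqref{e.coef},
\[
\sup_t\norm{\eps^{-1}f^\sharp(t)-g}_1\leq C\eps\Big(1+\int_1^\infty t^{-3-\gamma}\dd t\Big)\leq C\eps.
\]
Hence $\liminf_{t\to\infty}\eps^{-1}\dm(f(t))\geq\int\dist(g(\cdot,v),\M)\dd v-C\eps$. This is positive if $g\neq0$ and $\eps$ is small, in agreement with \cite{Lu19}.
\end{remark}

\section{Estimates from the entropy production}\label{s.diss}
From now on $\gamma\in[-3,-2]$. For $\Lambda>0$ let $\mathcal B_\Lambda$ be the set of $h\geq0$ on $\R^3$ with $\int h(1+|w|^2+\log_+h)\leq\Lambda$. The following argument is a qualitative form of that of Desvillettes \cite{De15}.

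\begin{lemma}\label{l.oneleaf}
If $h_n\in\mathcal B_\Lambda$ and $D(h_n)\to0$, then a subsequence converges in $L^1$ to an element of $\M\cap\mathcal B_\Lambda$. In particular $\M\cap\mathcal B_\Lambda$ is compact.
\end{lemma}
\begin{proof}
We may assume that $u_n:=\sqrt{h_n}\rightharpoonup u$ in $L^2$. If $u=0$, then $u_n\to0$ in $L^1_{\rm loc}$. Since $\mathcal B_\Lambda$ is uniformly integrable and tight, it follows that $h_n\to0$ in $L^1$.

Let $u\neq0$. For $0\leq\phi\in C_c^\infty$ we have, as distributions in $w$,
\[
\int\mathsf R(u_nu_{n*})\phi_*\dd w_*=\Big(\int(w-w_*)u_{n*}\phi_*\dd w_*\Big)\times\nabla u_n+u_n\int u_{n*}\,(w-w_*)\times\nabla\phi_*\dd w_* .
\]
The left side tends to zero in $L^2_{\rm loc}$, because $|w-w_*|^\gamma$ is bounded below on bounded sets.

Choose $\phi_1,\phi_2,\phi_3$ with $\int u\phi_j>0$, supported in small balls about three non-collinear points. The barycenters $w_{j,n}$ of $u_n\phi_j$ then converge to non-collinear points. Dividing by $\int u_n\phi_j$, we get
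\[
(w-w_{j,n})\times\nabla u_n=u_n\ell_{j,n}+o(1)\quad\text{in }L^2_{\rm loc},
\]
where the $\ell_{j,n}$ are affine in $w$ and converge. Subtracting these relations gives expressions of the same form for $(w_{2,n}-w_{1,n})\times\nabla u_n$ and $(w_{3,n}-w_{1,n})\times\nabla u_n$. These two vectors determine $\nabla u_n$. Hence $\nabla u_n=u_n\ell_n+o(1)$ in $L^2_{\rm loc}$, with $\ell_n$ affine and $\ell_n\to\ell$.

By Rellich's theorem and tightness, $h_n\to u^2$ in $L^1$. Thus $u^2\in\mathcal B_\Lambda$ and $D(u^2)=0$. The equation $\nabla u=u\ell$ shows that $u$ is smooth and positive. Then $D(u^2)=0$ reads $(w-w_*)\times(\ell(w)-\ell(w_*))=0$. So the linear part of $\ell$ is a multiple of the identity, and $u^2$, being integrable, is a Maxwellian.

The last claim follows since $D=0$ on $\M$.
\end{proof}

\begin{proposition}\label{p.diss}
For $K,\delta>0$ there are $D_0,r>0$ with the following property. If $\mathcal N(F)\leq K$ and $\int D(F)\dd z\leq D_0$, then
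\[
\dm(F)\leq\delta\qquad\text{and}\qquad\sup_{|k|\leq r}\norm{F(z,w+k)-F(z,w)}_1\leq\delta .
\]
\end{proposition}
\begin{proof}
Choose $R$ such that $\iint_{|z|>R}F\leq\delta/7$. For $E\subset\R^3_z$ and $A>1$,
\[
\iint_{E\times\R^3}F\leq A|E||B_A|+K/\log A+K/A^2 .
\]
So there is $e=e(K,\delta)>0$ such that this integral is at most $\delta/7$ whenever $|E|\leq2e$.

Put $\Lambda=K/e$. By Lemma~\ref{l.oneleaf} there is $D_1>0$ such that every $h\in\mathcal B_\Lambda$ with $D(h)\leq D_1$ lies within $\delta/(7|B_R|)$ of $\M\cap\mathcal B_\Lambda$. Let $D_0=eD_1$, and let $E$ be the set of $z$ for which $F(z,\cdot)\notin\mathcal B_\Lambda$ or $D(F(z,\cdot))>D_1$. By Chebyshev's inequality $|E|\leq2e$.

Compare $F(z,\cdot)$ with an element of $\M\cap\mathcal B_\Lambda$ for $z\in B_R\setminus E$, and with $0$ otherwise. This gives $\dm(F)\leq3\delta/7$, and
\[
\norm{F(z,w+k)-F(z,w)}_1\leq\frac{6\delta}7+|B_R|\sup_{M\in\M\cap\mathcal B_\Lambda}\norm{M(\cdot+k)-M}_{L^1}.
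\]
By compactness, the last term is at most $\delta/7$ when $|k|$ is small.
\end{proof}

\section{An averaging lemma on short time intervals}\label{s.avg}
The next lemma transfers regularity from $w$ to $z$, as in \cite{GLPS88,Bo02}. Its proof is a positive commutator argument; compare \cite{JLT22}. We need the explicit dependence on the scales. Let $\widehat U(s,\xi,\eta)$ be the unitary Fourier transform of $U$ in $(z,w)$.

\begin{lemma}\label{l.avg}
Let $I$ be an open interval of length $\lambda$, and let $I'$ be its middle half. Let $U\in L^1(I\times\R^6)$ vanish for large $|w|$ and satisfy $0\leq U\leq N$. Let $p\neq0$ be constant, and put $S:=\partial_sU+p\,w\cdot\nabla_zU$. Suppose that, for some $r,\sigma>0$,
\begin{equation}\label{e.source}
|\langle S,\varphi\rangle|\leq\sigma\sum_{j=0}^2r^j\norm{\nabla_w^j\varphi}_{L^\infty}\qquad\text{for all }\varphi\in C_c^\infty(I\times\R^6).
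\end{equation}
Set
\[
B^2:=\frac1\lambda\int_I\norm{U}_2^2\dd s,\qquad\omega^2:=\frac1\lambda\int_I\iint\min(1,|r\eta|^2)|\widehat U|^2 .
\]
Then, with an absolute constant $C$,
\[
\frac1\lambda\int_{I'}\iint\min(1,|p\lambda r\xi|^2)|\widehat U|^2\leq C(B\omega+N\sigma).
\]
\end{lemma}
\begin{proof}
Let $\zeta\in C_c^\infty(I)$ satisfy $0\leq\zeta\leq1$, $\zeta=1$ on $I'$, and $|\zeta'|\leq C/\lambda$. Mollification in $(s,z)$ commutes with the transport operator, and preserves \eqref{e.source} near the support of $\zeta$. So we may assume that $U$ is smooth in $(s,z)$, with derivatives in $L^1\cap L^\infty$. Then $S\in L^1$, and \eqref{e.source} extends to test functions which are bounded with their derivatives but not compactly supported in $(z,w)$.

Put $X=p\lambda r\xi$ and $Y=r\eta$. Let $A$ be the Fourier multiplier with the real, even symbol
\[
m:=\frac{X\cdot Y}{1+|X|^2}\,e^{-|Y|^2}.
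\]
Up to dilations, its kernel is a sum of products of a first derivative of $e^{-|z|}/|z|$ with a first derivative of a Gaussian in $w$. Both factors are integrable. Hence $r^j\norm{\nabla_w^jAU}_{L^\infty}\leq CN$ for $j\leq2$. Also $|m|\leq C\min(1,|Y|)$, and
\[
\lambda p\,\xi\cdot\nabla_\eta m=\frac{|X|^2-2(X\cdot Y)^2}{1+|X|^2}\,e^{-|Y|^2}\geq\frac{|X|^2}{1+|X|^2}-C\min(1,|Y|^2).
\]
Multiply $\partial_s\widehat U-p\,\xi\cdot\nabla_\eta\widehat U=\widehat S$ by $2\zeta m\overline{\widehat U}$, take real parts, and integrate by parts. This gives
\[
\iiint\zeta\,(p\,\xi\cdot\nabla_\eta m)|\widehat U|^2=\iiint\zeta'm|\widehat U|^2+2\langle S,\zeta AU\rangle\leq CB\omega+CN\sigma .
\]
Since $\omega\leq B$, the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{t.large}}\label{s.large}
Let $F$ be given by \eqref{e.leaf}, and let $K$ be as in \eqref{e.K}.

\begin{proof}[Proof of \eqref{e.main}]
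Fix $\delta\in(0,1)$. We show that $\dm(F(t_*))\leq7\delta$ for all large $t_*$.

\emph{Step 1: one collision time.} Let $t_*\geq2$. Put $\ell=t_*^{1+\gamma}\leq1/t_*$, and introduce the time
\[
s=(1/t_*-1/t)/\ell\in[-1,0].
\]
On this interval $t\in[t_*/2,t_*]$, and $s=0$ corresponds to $t_*$. As a function of $s$, $F$ solves \eqref{e.general} with
\[
p=-\ell,\qquad\kappa=(t/t_*)^{-1-\gamma}\in[1/4,1].
\]
By \eqref{e.K},
\begin{equation}\label{e.tail}
\int_{-1}^0\!\int D(F)\dd z\dd s\leq4\int_{t_*/2}^\infty t^{-3-\gamma}\int D(F)\dd z\dd t\longrightarrow0\qquad\text{as }t_*\to\infty .
\end{equation}

\emph{Step 2: truncation.} Let $\beta(y)=Ny/(N+y)$, and let $\chi(w)=\chi_0(w/R)$ be a cutoff equal to one on $B_R$ and supported in $B_{2R}$. Put $U:=\chi\beta(F)$. By \eqref{e.K} we can fix $N,R\geq1$ such that, at all times,
\begin{equation}\label{e.trunc}
\norm{F-U}_1\leq\delta,\qquad\iint_{|z|>R}F\leq\delta .
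\end{equation}
Below, $C_*$ denotes constants depending only on $K,N,R,\gamma$. We also use a parameter $\delta_1\in(0,1/2)$, to be fixed at the end in terms of $C_*$ and $\delta$.

Take $D_0$ and $r\leq\delta_1$ from Proposition~\ref{p.diss}, with accuracy $\delta_1$. Call $s$ \emph{good} if $\int D(F(s))\dd z\leq D_0$. At a good time, $\dm(F)\leq\delta_1$, and for $|k|\leq r$,
\[
\norm{U(z,w+k)-U(z,w)}_2^2\leq N\norm{U(z,w+k)-U(z,w)}_1\leq C_*\delta_1 .
\]
Averaging over $k\in B_r$, we get
\begin{equation}\label{e.wreg}
\iint\min(1,|r\eta|^2)|\widehat U(s)|^2\leq C_*\delta_1\qquad\text{for good }s .
\end{equation}

\emph{Step 3: a window with little defect.} Since $\mathfrak d_\beta\geq0$, the distribution
\[
\mu:\varphi\longmapsto-\iiint\big(\beta(F)\T\varphi+\kappa\mathcal A_\beta[\varphi]\big)
\]
is a nonnegative measure on $(-1,0)\times\R^6$. By \eqref{e.coef}, at each time,
\begin{equation}\label{e.Abound}
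\iint|\mathcal A_\beta[\chi\varphi]|\dd z\dd w\leq C_*\sum_{j=0}^2\norm{\nabla_w^j\varphi}_{L^\infty}.
\end{equation}
Test $\mu$ with $\chi(w)$ times cutoffs in $s$ and $z$ that increase to one. Since $\beta(F)\leq F$, this shows that $\nu:=\chi\mu$ has total mass at most $C_*$.

Fix integers $j_0\geq1$ and $J$ with $2^{-j_0}\leq\delta_1r^2$ and $J\geq1/\delta_1$. Among the $J$ disjoint intervals $(-2^{1-j},-2^{-j})$, $j_0\leq j<j_0+J$, there is one, $I=(-2\lambda,-\lambda)$, such that
\[
\nu(I\times\R^6)\leq C_*\delta_1.
\]
The length $\lambda$ may depend on $t_*$, but
\[
2^{-j_0-J}\leq\lambda\leq\delta_1r^2 ,
\]
and these bounds do not. By \eqref{e.tail}, for all large $t_*$,
\begin{equation}\label{e.bad}
\big|\{s\in(-1,0):s\text{ is not good}\}\big|<\delta_1r\lambda .
\end{equation}

\emph{Step 4: regularity at one time.} For $\varphi\in C_c^\infty(I\times\R^6)$,
\[
\langle\T U,\varphi\rangle=\int\varphi\dd\nu+\iiint\kappa\mathcal A_\beta[\chi\varphi].
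\]
By \eqref{e.Abound}, condition \eqref{e.source} holds with $\sigma=C_*(\delta_1+\lambda r^{-2})\leq C_*\delta_1$. Also $B^2\leq NK$, and \eqref{e.wreg} and \eqref{e.bad} give $\omega^2\leq C_*\delta_1$. By Lemma~\ref{l.avg}, there is a regular time $s_1\in I$ at which
\[
\iint\Big(\min(1,|\ell\lambda r\xi|^2)+\min(1,|r\eta|^2)\Big)|\widehat U(s_1)|^2\leq C_*\delta_1^{1/2}.
\]

Let $V$ be the convolution of $U(s_1)$ with a standard nonnegative mollifier, of radius $\ell\lambda r$ in $z$ and $r$ in $w$. Then $\norm{U(s_1)-V}_2\leq C_*\delta_1^{1/4}$. Both functions vanish for $|w|>2R+1$, and each has mass at most $\delta$ in $\{|z|>R+1\}$. Together with \eqref{e.trunc}, this gives
\begin{equation}\label{e.V}
\norm{F(s_1)-V}_1\leq3\delta+C_*\delta_1^{1/4}.
\end{equation}

\emph{Step 5: propagation up to $t_*$.} For $s\in[s_1,0]$ let
\[
\bar G(s,z,w):=V(z+\ell(s-s_1)w,w),
\]
so that $\T\bar G=0$. Since $\ell(s-s_1)\leq2\ell\lambda$, the two radii of the mollifier give
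\[
0\leq\bar G\leq N,\qquad|\nabla_w^2\bar G|\leq C_*r^{-2},\qquad\norm{\partial_s\bar G}_1\leq C_*(\lambda r)^{-1}.
\]
By \eqref{e.Qbound}, $\norm{Q(F,\bar G)}_1\leq C_*r^{-2}$. Proposition~\ref{p.stab}, with weight identically one, and \eqref{e.V} now show that for \emph{every} $s\in[s_1,0]$,
\[
\norm{F(s)-\bar G(s)}_1\leq3\delta+C_*\delta_1^{1/4}+C_*\lambda r^{-2}\leq3\delta+C_*\delta_1^{1/4}.
\]

By \eqref{e.bad} there is a good time $s_2\in(-\delta_1r\lambda,0)$. For this time, $\norm{\bar G(0)-\bar G(s_2)}_1\leq C_*\delta_1$. The functional $\dm$ is $1$-Lipschitz on $L^1$, so
\[
\dm(F(0))\leq\dm(F(s_2))+\norm{F(0)-F(s_2)}_1\leq6\delta+C_*\delta_1^{1/4}.
\]
The constant $C_*$ does not depend on $\delta_1$. Choosing $\delta_1$ with $C_*\delta_1^{1/4}\leq\delta$ completes the proof.
\end{proof}

\begin{proof}[Proof of (1)--(3)]
By Proposition~\ref{p.diss}, $\dm(F(t))>\delta$ implies $\int D(F(t))\dd z>D_0(K,\delta)$. So (1) follows from \eqref{e.K}.

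For (2), the identity \eqref{e.shear} gives $F(t_n,z,w)\to f_\infty(w,z)$ in $L^1$. By \eqref{e.main}, $\dist(f_\infty(\cdot,z),\M)=0$ for a.e.\ $z$. The set $\M$ is closed in $L^1$. Indeed, Maxwellians that converge to a nonzero limit are tight and uniformly integrable, so their parameters stay in a compact set.

For (3), the first function is $\int F(t,\cdot,w)\dd w$. By \eqref{e.mass}, its integral against a bounded Lipschitz function $\chi$ converges as $t\to\infty$. Since $|v-x/t|=|w|/t$, the corresponding integral of the second function differs from it by at most $K\norm{\nabla\chi}_\infty/t$. Both families are weakly precompact in $L^1$, by the bounds on the entropy and the second moments. This proves (3).
\end{proof}

\section{Proof of Theorem \ref{t.vacuum}}\label{s.vacuum}
In this section $\gamma=-3$. We use the following known result. Local existence and uniqueness are in \cite{HST19,Fo10}, global regularity is in \cite{GS25}, and the convergence is \cite[Theorem~2]{CDH17}.

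\begin{theorem}\label{t.hom}
Let $h_0\geq0$ satisfy $|\partial^\alpha h_0|\leq C_\alpha e^{-c|w|^2}$ for all $\alpha$. Then $\partial_\tau h=Q(h,h)$ has a unique nonnegative solution $h\in C^\infty([0,\infty);\mathcal S(\R^3))$ with datum $h_0$. It conserves mass, momentum and energy, and
\[
H(h(\tau))+\int_0^\tau D(h)=H(h_0).
\]
As $\tau\to\infty$, $H(h(\tau))\to H(M)$ and $h(\tau)\to M$ in $L^1$, where $M\in\M$ has the same mass, momentum and energy as $h_0$.
\end{theorem}

We pass to leaf variables, and write $\bar G(\tau,z,w):=\bar g(\tau,w,z)$. We regard $M_g$ and $M_g^*$ as functions of $(z,w)$ in the same way.

Fix $z_0$ and $L$. By \eqref{e.Qbound} there is $C_0=C_0(z_0,L)$ such that
\begin{equation}\label{e.C0}
\norm{Q(h,\bar G(\tau,z_0,\cdot))}_{L^1_w}\leq C_0\norm{h}_{L^1_w}\qquad(\tau\leq L).
\end{equation}
The proof of Proposition~\ref{p.stab} without the variable $z$, followed by Gr\"onwall's inequality, gives for $\tau\leq L$
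\begin{equation}\label{e.zcont}
\norm{\bar G(\tau,z,\cdot)-\bar G(\tau,z_0,\cdot)}_{L^1_w}\leq e^{2C_0L}\norm{g(\cdot,z)-g(\cdot,z_0)}_{L^1_w}\leq Ce^{2C_0L}|z-z_0| .
\end{equation}
In particular $\bar G$ is measurable. By dominated and monotone convergence in $z$, the map $\tau\mapsto\bar G(\tau)\in L^1(\R^6)$ is continuous, and
\begin{equation}\label{e.homlimit}
\bar G(\tau)\to M_g\text{ in }L^1,\qquad H(\bar G(\tau))\to H(M_g)\qquad\text{as }\tau\to\infty .
\end{equation}

It suffices to estimate $\mathcal E_{\eps_n}(t_n)$ along arbitrary sequences $\eps_n\to0$ and $t_n<T_{\eps_n}$. After extracting a subsequence we are in one of three cases:
\begin{itemize}
\item $t_n$ is bounded;
\item $t_n\to\infty$ and $\eps_nt_n$ converges;
\item $\eps_nt_n\to\infty$.
\end{itemize}
Let $G_n$ be $\eps_n^{-1}f_{\eps_n}$ in leaf variables. By Lemma~\ref{l.leaf}, it solves \eqref{e.general} with $p=-t^{-2}$ and $\kappa=\eps_n$. Moreover $\mathcal N(G_n(t))\leq K$, with $K$ independent of $n$.

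\subsection{Bounded times}
In the original variables, $\eps^{-1}f_\eps$ solves \eqref{e.general} with $p=1$ and $\kappa=\eps$. Apply Proposition~\ref{p.stab} with $\chi\equiv1$ and the comparison function $g(x-tv,v)$. By \eqref{e.Qbound},
\begin{equation}\label{e.early}
\sup_{t\leq t_0}\norm{\eps^{-1}f_\eps^\sharp(t)-g}_1\leq\norm{g_\eps-g}_1+C(t_0)\eps
\end{equation}
for each fixed $t_0$. Since $\bar g(\eps_nt_n)\to g$, this settles the first case.

\subsection{The collision time scale}
\begin{proposition}\label{p.middle}
If $t_n\to\infty$ and $\eps_nt_n\to\tau<\infty$, then $G_n(t_n)\to\bar G(\tau)$ in $L^1(\R^6)$.
\end{proposition}
\begin{proof}
Fix $L>\tau$, a point $z_0$, and $r\in(0,1]$. Let $\chi(z)$ be a cutoff equal to one on $B(z_0,3r)$ and supported in $B(z_0,4r)$. Put
\[
E_n(t):=\norm{\chi\,\big(G_n(t,z,w)-\bar G(\eps_nt,z_0,w)\big)}_1 .
\]
The comparison function $h(t,w):=\bar G(\eps_nt,z_0,w)$ satisfies
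\[
\T h-\eps_nQ(G_n,h)=\eps_nQ(h-G_n,h).
\]
Almost every $t_0>1$ is a regular time for all the $G_n$ that are defined there. For such $t_0$ and $t\in[t_0,t_n]$, Proposition~\ref{p.stab} and \eqref{e.C0} give
\[
E_n(t)\leq E_n(t_0)+\frac{3K\norm{\nabla\chi}_\infty}{t_0}+2\eps_nC_0\int_{t_0}^tE_n\dd t' .
\]
By \eqref{e.early}, $E_n(t_0)\to\norm{\chi\,(g(w,z-w/t_0)-g(w,z_0))}_1$. We apply Gr\"onwall's inequality, let $n\to\infty$, and then let $t_0\to\infty$. This yields
\[
\limsup_nE_n(t_n)\leq e^{2C_0L}\norm{\chi\,(g(w,z)-g(w,z_0))}_1\leq Ce^{2C_0L}r^4 .
\]

Let $\delta>0$. By this bound and \eqref{e.zcont}, every $z_0$ has a radius $r=r(z_0)\leq1$ such that
\[
\limsup_n\int_{B(z_0,3r)}\norm{G_n(t_n)-\bar G(\eps_nt_n)}_{L^1_w}\dd z\leq\delta\,|B(z_0,r)| .
\]
Cover $\overline{B_R}$ by finitely many balls $B(z_0,r(z_0))$ with centers in $\overline{B_R}$. Select a disjoint subfamily whose triples still cover. Summing over this subfamily, the upper limit of the integral over $B_R$ is at most $\delta|B_{R+1}|$. Let $\delta\to0$. The region $|z|>R$ contributes $O(R^{-2})$, so letting $R\to\infty$ finishes the proof.
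\end{proof}

By \eqref{e.shear}, this settles the second case. Part (1) of Theorem~\ref{t.vacuum} is proved.

\subsection{Later times}
Assume now that $\eps_nt_n\to\infty$. By \eqref{e.shear} and \eqref{e.homlimit},
\begin{equation}\label{e.reduce}
\limsup_n\mathcal E_{\eps_n}(t_n)\leq\limsup_n\norm{G_n(t_n)-M_g}_1 .
\end{equation}
By Lemma~\ref{l.entropy} we may assume that $G_n(t_n)\rightharpoonup G_*$ in $L^1$.

\begin{lemma}\label{l.constraints}
We have $\int G_*\dd w=\rho_g$ almost everywhere, and
\begin{equation}\label{e.constraints}
\limsup_n\iint|w|^2G_n(t_n)\leq\iint|w|^2M_g,\qquad\limsup_nH(G_n(t_n))\leq H(M_g).
\end{equation}
Moreover, for each $L>0$, $(G_n\log G_n)(L/\eps_n)\to(\bar G\log\bar G)(L)$ in $L^1$.
\end{lemma}
\begin{proof}
By Proposition~\ref{p.middle}, $G_n(\tau/\eps_n)\to\bar G(\tau)$ in $L^1$ for every $\tau>0$. The first claim follows from \eqref{e.mass} on $[1/\eps_n,t_n]$, whose right side is $O(\eps_n)$. The energy bound follows from \eqref{e.leafbounds}.

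By lower semicontinuity of $D$, Fatou's lemma in $z$ and then in $\tau$, and Theorem~\ref{t.hom},
\[
\liminf_n\ \eps_n\int_1^{L/\eps_n}\!\!\int D(G_n)\dd z\dd t\geq\int_0^L\!\!\int D(\bar G)\dd z\dd\tau=H(g)-H(\bar G(L)).
\]
Hence \eqref{e.leafbounds} gives
\[
\limsup_n\ \sup_{L/\eps_n\leq t\leq t_n}H(G_n(t))\leq H(\bar G(L)).
\]
Taking $t=t_n$ and letting $L\to\infty$ gives the entropy bound in \eqref{e.constraints}. Taking $t=L/\eps_n$ and using Lemma~\ref{l.entropy}(2) gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.vacuum}(2)]
Let $\rho_0$ be the probability density proportional to $e^{-\jap{z}}$. For $\delta\in(0,1)$ put
\[
\rho_\delta:=(1-\delta)\rho_g+\delta\rho_0,\qquad M_\delta(z,w):=\rho_\delta(z)(2\pi\theta_*)^{-3/2}e^{-|w|^2/2\theta_*}.
\]
Since $|\log\rho_\delta|\leq C_\delta\jap{z}$ and the second moments are bounded, Lemma~\ref{l.constraints} gives
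\[
\iint G_n(t_n)\log\rho_\delta\to\int\rho_g\log\rho_\delta\geq\int\rho_g\log\rho_g+\log(1-\delta).
\]
Recall that $\iint|w|^2M_g=3\theta_*$ and $\Delta(g)=H(M_g)-H(M_g^*)$. With \eqref{e.constraints} we obtain
\[
\limsup_n\iint G_n(t_n)\log\frac{G_n(t_n)}{M_\delta}\leq\Delta(g)-\log(1-\delta).
\]
Apply the Csisz\'ar--Kullback--Pinsker inequality and let $\delta\to0$. Then
\[
\limsup_n\norm{G_n(t_n)-M^*_g}_1\leq\sqrt{2\Delta(g)}.
\]
The same inequality gives $\norm{M_g-M_g^*}_1\leq\sqrt{2\Delta(g)}$. We conclude by \eqref{e.reduce}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.vacuum}(3)]
We may assume $\alpha\geq1$. Smooth solutions satisfy the local momentum balance and the local entropy inequality,
\begin{align}
\partial_t\int wG_n\dd w-t^{-2}\nabla_z\cdot\int w\otimes w\,G_n\dd w&=0,\label{e.mom}\\
\partial_t\int G_n\log G_n\dd w-t^{-2}\nabla_z\cdot\int w\,G_n\log G_n\dd w&\leq0.\label{e.locent}
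\end{align}
Test \eqref{e.mom} with a function of $z$ on $[1/\eps_n,t_n]$. The flux contributes $O(\eps_n)$. By Proposition~\ref{p.middle} and the bound on the second moments,
\[
\int wG_*\dd w=\int wM_g\dd w\qquad\text{for a.e.\ }z .
\]

We next bound the entropy flux. For $t\geq1/\eps_n$ the hypothesis gives
\[
\log_+G_n\leq\log(1/\eps_n)+(1+t)^\alpha\leq Ct^\alpha.
\]
Therefore
\[
\iint|w|G_n\log_+G_n\leq\Big(\iint|w|^2G_n\Big)^{1/2}\Big(\iint G_n\log_+^2G_n\Big)^{1/2}\leq CKt^{\alpha/2}.
\]
Also $\iint|w|G_n\log_-G_n\leq CK$, by \eqref{e.neg} with $\Psi=|z|+|w|$.

Let $L\geq1$ and $0\leq\Theta\in C_c^\infty(\R^3_z)$. Integrating \eqref{e.locent} over $[L/\eps_n,t_n]$, we get
\[
\iint\Theta\,(G_n\log G_n)(t_n)\leq\iint\Theta\,(G_n\log G_n)(L/\eps_n)+CK\norm{\nabla\Theta}_\infty\,\eps_n^{1-\alpha/2}.
\]
Let $n\to\infty$, using Lemmas~\ref{l.entropy}(1) and~\ref{l.constraints}, and then let $L\to\infty$. Since $\Theta$ is arbitrary,
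\begin{equation}\label{e.leafent}
H(G_*(z,\cdot))\leq H(M_g(z,\cdot))\qquad\text{for a.e.\ }z .
\end{equation}

Where $\rho_g(z)=0$, both $G_*$ and $M_g$ vanish. Elsewhere let $\theta(z)$ be the temperature of $M_g(z,\cdot)$. The two leaves have the same mass and momentum, so
\begin{align*}
0\leq\int G_*\log\frac{G_*}{M_g}\dd w&=H(G_*(z,\cdot))-H(M_g(z,\cdot))+\frac1{2\theta(z)}\int|w|^2(G_*-M_g)\dd w\\
&\leq\frac1{2\theta(z)}\int|w|^2(G_*-M_g)\dd w ,
\end{align*}
by \eqref{e.leafent}. Thus no leaf of $G_*$ has less energy than the corresponding leaf of $M_g$. By \eqref{e.constraints} and Fatou's lemma, the total energy of $G_*$ is at most that of $M_g$. So the energies agree on almost every leaf, and the last display forces $G_*=M_g$.

The entropy bound in \eqref{e.constraints} and Lemma~\ref{l.entropy}(2) now give $G_n(t_n)\to M_g$ in $L^1$. By \eqref{e.reduce}, the proof is complete.
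\end{proof}

\end{document}
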